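\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Nmax}{N_{\max}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The Hartree expansion for a bosonic atom or ion\\ up to the binding threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study $N$ non-relativistic ``bosonic electrons'' bound to a fixed nucleus of charge $Z$. The ground state energy and the reduced density matrices are expanded to all orders in $1/N$, the latter in trace norm. The expansions are uniform over all $Z$ for which a ground state exists. This includes the binding threshold, where the spectral gap closes. We deduce that for large $Z$ the energy is convex in $N$, and that for large $N$ a ground state exists if and only if $Z\ge Z_*(N)=(N-\nu)/t_c+O(1/N)$. Here $t_c\approx1.21$ is the critical Hartree mass and $\nu$ is given by Bogoliubov theory. In particular, the nucleus binds $t_cZ+O(1)$ bosons. The proof confines the ion to a large ball, expands there with constants polynomial in the radius, and removes the ball by a decay estimate that survives at the threshold.
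\end{abstract}

\section{Introduction}

An atom whose ``electrons'' are bosons, such as the anti-$\alpha$ particles envisaged in \cite{Kie}, can hold many more of them than neutrality requires. Benguria and Lieb \cite{BL} and Solovej \cite{Sol} showed that a nucleus of charge $Z$ binds $t_cZ+o(Z)$ bosons, where $t_c\approx1.21$ comes from Hartree theory. Kiessling \cite{Kie} proved that in the binding range the marginals of Born's ground state ensemble converge weakly to products of Hartree densities. He asked about convergence in trace norm, and he stated three conjectures on the binding threshold.

Informally, our results are these.
\begin{itemize}
\item[$(i)$] Whenever a ground state exists, its energy and reduced density matrices have expansions to all orders in $1/N$, with errors uniform in $Z$.
\item[$(ii)$] For large $Z$, the ground state energy is convex in $N$, over all $N$.
\item[$(iii)$] For large $N$, a ground state exists exactly when $Z\ge Z_*(N)$, and $Z_*(N)$ also has an expansion to all orders.
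\item[$(iv)$] The maximal number of bound particles is $\lfloor t_cZ+\nu+O(1/Z)\rfloor$, for a constant $\nu$.
\end{itemize}
Section 2 contains the precise statements and Section 3 the proofs. We first compare them with earlier work, writing $t=(N-1)/Z$.

Concerning $(i)$, convergence in trace norm for $t\le t_c$, without a rate, is due to Lewin, Nam and Rougerie \cite{LNR}. For fixed $t<t_c$, Lewin, Nam, Serfaty and Solovej \cite{LNSS} established the Bogoliubov correction. Bo{\ss}mann, Petrat and Seiringer \cite[Remark 3.6]{BPS} obtained all higher orders. The binding energy was treated in \cite{Bach} to leading order and in \cite{BLMP} to all orders. The results of \cite{LNSS,BPS,BLMP} rest on the spectral gap of the Hartree operator, which vanishes at $t_c$. What is new in $(i)$ is its validity up to and at the threshold, on which $(ii)$--$(iv)$ depend.

Item $(ii)$ is the bosonic case, for large $Z$, of the convexity conjecture; see \cite[Ch.~12]{LS} and \cite{Nam}. Items $(ii)$ and $(iii)$ prove Conjecture 2 of \cite{Kie} for large $Z$ and Conjecture 1 for large $N$. Ground states at threshold, and their decay at fixed $N$, were studied in \cite{Gri,BFLS,HJL}.

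Item $(iv)$ is the bosonic counterpart of the ionization conjecture, whose fermionic form $N\le Z+C$ was recently announced in \cite{OAI}. For bosons, the results known to us are the limit of \cite{BL,Sol} and explicit upper bounds with a larger leading coefficient \cite{Lieb84,BG}.

Our method borrows several ideas. That a distant particle sees a repulsive effective potential goes back to \cite{Sol,BLLS}. The excitation Fock space and the localization in it are from \cite{LNSS}. The Rayleigh--Schr\"odinger expansion around Bogoliubov theory is that of \cite{BPS}, which we write in a non-unitary form in the manner of Dyson \cite{Dys}. We add two things: a weighted inequality that replaces the missing gap, and a comparison of balls of different radii that produces smooth coefficients up to $t_c$.

Two limitations should be stated at once. We do not treat small $N$ and $Z$. We also do not determine the sign of $\nu$, on which Conjecture 3 of \cite{Kie} turns out to depend.

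\section{Statement of results}

\subsection{The $N$-body variational principle}

In units in which $\hbar$, twice the particle mass, and the absolute particle charge equal one, the Hamiltonian is
\[
\sum_{j=1}^N\Big(-\Delta_j-\frac{Z}{|x_j|}\Big)+W,\qquad W=\sum_{i<j}v(x_i-x_j),\qquad v(x)=\frac1{|x|}.
\]
It acts on symmetric functions in $L^2(\R^{3N})$, and $Z>0$ is real. Let $\cE(Z,N)$ be the bottom of its spectrum, with $\cE(Z,0)=0$. A dilation by $Z$ turns it into $Z^2H_N$, where
\[
H_N=\sum_{j=1}^N\big(-\Delta_j-v(x_j)\big)+gW,\qquad g=\frac1Z,\qquad t=g(N-1).
\]
We write $E(N)=E(N,g)=Z^{-2}\cE(Z,N)$. A \emph{ground state} is a normalized eigenfunction $\Psi$ of $H_N$ with eigenvalue $E(N)$. As in \cite{Kie}, it is called \emph{proper} if $E(N)<E(N-1)$. Its $k$-particle reduced density matrix, of trace one, is denoted by $\gamma_k$. We set
\begin{align*}
Z_*(N)&=\inf\{Z:\cE(Z,N)<\cE(Z,N-1)\},\\
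\Nmax(Z)&=\max\{N:\cE(Z,N)<\cE(Z,N-1)\}.
\end{align*}

We use the following standard facts \cite{LS,Nam}.
\begin{itemize}
\item The energy $E(N)$ is unchanged if the symmetry requirement is dropped. A ground state, if there is one, is unique up to a phase and is taken positive.
\item The essential spectrum of $H_N$ is $[E(N-1),\infty)$ (HVZ theorem). So $E(N)\le E(N-1)$, and strict inequality yields a ground state.
\item A proper ground state exists if $t<1$ (Zhislin). No ground state exists if $t\ge2$ (Lieb \cite{Lieb84}).
\end{itemize}

\subsection{The Hartree approximation}

Let $D(\sigma,\sigma')=\int\sigma\,(v*\sigma')$ and $\|\sigma\|_D^2=D(\sigma,\sigma)$. For $\rho\ge0$ with $\sqrt\rho\in H^1(\R^3)$ put
\[
\cH(\rho)=\|\nabla\sqrt\rho\|^2-\int v\rho+\tfrac12\|\rho\|_D^2,\qquad e(t)=\inf\Big\{\cH(\rho):\int\rho=t\Big\}.
\]
By \cite{BBL,Lieb81} there is a $t_c\in(1,2)$, numerically $1.21$ \cite{Bau}, with the following properties. The function $e$ is convex and $C^1$. It is strictly decreasing on $[0,t_c]$ and constant afterwards. For $0<t\le t_c$ there is a unique minimizer $\rho_t=tu_t^2$, with $u_t>0$, and
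\[
h_t:=-\Delta-v+v*\rho_t-e'(t)\ge0,\qquad h_tu_t=0 .
\]
Let $u_0$ be the hydrogen ground state. For $t>t_c$ put $\rho_t=\rho_{t_c}$, $u_t=u_{t_c}$ and $h_t=h_{t_c}$.

\begin{thm}\label{t:exp}
(Uniform expansion to all orders.)
There are $C^\infty$ functions $\veps_j$ and $\gamma_{k,j}$ on $[0,t_c]$, for $j\ge0$ and $k\ge1$, with values in $\R$ and in the trace class respectively, which have the following properties. On $[0,t_c]$,
\[
t\veps_0(t)=e(t),\qquad \gamma_{k,0}(t)=|u_t\ra\la u_t|^{\otimes k},\qquad \kappa(t):=(t\veps_0)''(t)>0 .
\]
Extend these functions smoothly past $t_c$ in any way. Then for all $m,k$ there is a $C$ such that, for all $N\ge C$ and every $Z$ for which a ground state exists,
\begin{align}
\Big|Z^{-2}\cE(Z,N)-\sum_{j=0}^m\veps_j(t)N^{1-j}\Big|&\le CN^{-m},\label{e:E}\\
\Big\|\gamma_k-\sum_{j=0}^m\gamma_{k,j}(t)N^{-j}\Big\|_{\rm tr}&\le CN^{-m-1}.\label{e:gamma}
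\end{align}
\end{thm}

\begin{rem}
For $0<t<t_c$, comparison with \cite{LNSS} identifies $\veps_1(t)$ as the ground state energy of the Bogoliubov Hamiltonian, in the present units. The Bogoliubov ground state is not the vacuum, so the same comparison gives $\gamma_{1,1}(t)\neq0$. The rate $1/N$ in \eqref{e:gamma} for $m=0$ is therefore optimal.
\end{rem}

\subsection{The nuclear charge needed to bind $N$ bosons}

\begin{thm}\label{t:convex}
(Convexity.)
There is a $Z_0$ such that for $Z\ge Z_0$ the sequence $(\cE(Z,N))_{N\ge0}$ is convex. A proper ground state exists for every $1\le N\le\Nmax(Z)$. Uniformly in $1\le N<\Nmax(Z)$,
\[
\cE(Z,N+1)-2\cE(Z,N)+\cE(Z,N-1)=Z\kappa(t)+O(Z^{4/5}).
\]
\end{thm}

\begin{thm}\label{t:thr}
(The binding threshold.)
There is an $N_0$ such that for $N\ge N_0$ a ground state exists if and only if $Z\ge Z_*(N)$. It is proper if and only if $Z>Z_*(N)$. There are constants $z_j$ such that, for every $m$,
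\begin{equation}\label{e:Z}
Z_*(N)=\frac{N-\nu}{t_c}+\sum_{j=1}^m\frac{z_j}{N^{j}}+O(N^{-m-1}),\qquad
\nu=\frac32-\frac{\veps_0'(t_c)+\veps_1'(t_c)}{\kappa(t_c)} .
\end{equation}
Consequently $\Nmax(Z)=\lfloor t_cZ+\nu+O(1/Z)\rfloor$ as $Z\to\infty$.
\end{thm}

In particular, $t\le t_c+C/N$ whenever a ground state exists. We also obtain the Bogoliubov correction for every ratio of $N$ to $Z$.

\begin{cor}\label{c:all}
Let $\tau=\min\{t,t_c\}$. Uniformly for large $N$ and large $Z$,
\[
\cE(Z,N)=Z^3e(\tau)+Z^2\big(\veps_0(\tau)+\veps_1(\tau)+O(N^{-1}+Z^{-1})\big).
\]
\end{cor}

\subsection{Born's statistical ensemble}

Let $(X_1,\dots,X_N)$ have the probability density $\Psi^2$. The law of large numbers of \cite{Kie} takes the following quantitative form.

\begin{cor}\label{c:born}
For large $N$, every ground state, and every bounded symmetric function $f$ on $(\R^3)^k$,
\[
\mathbb E\,\Big|\binom Nk^{-1}\sum_{i_1<\dots<i_k}f(X_{i_1},\dots,X_{i_k})-\int f\,(u_t^2)^{\otimes k}\Big|^2\le \frac{C_k\|f\|_\infty^2}{N}.
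\]
\end{cor}

\section{Proofs of the Theorems}

The constants $C,c>0$ do not depend on $N$, $g$, $t$ or the radius $R$ below. They may depend on the order of an expansion or of a derivative. The ball of radius $r$ about the origin is $B_r$. We often use the ground state (IMS) identity and the inequalities
\begin{equation}\label{e:hardy}
\|v^2*f^2\|_\infty\le4\|\nabla f\|^2,\qquad \Big|\int\zeta\sigma\Big|\le\|\nabla\zeta\|\,\|\sigma\|_D\quad(\zeta\in C_c^\infty).
\end{equation}
The first is Hardy's inequality. Since $-\frac12\Delta-v\ge-\frac12$, the $u_t$ are bounded in $H^1$. Expanding the Coulomb term of $\cH$ gives
\begin{equation}\label{e:id}
\cH(\rho)=e(t)+\la\sqrt\rho,h_t\sqrt\rho\ra+\tfrac12\|\rho-\rho_t\|_D^2\qquad\text{if }\int\rho=t .
\end{equation}

\subsection{Proof of Theorem \ref{t:exp}}

\subsubsection{Uniform decay of ground states}

We begin with crude estimates of a familiar type \cite{BL,Bach}. The one-body density of a normalized $n$-particle state $\Phi$ is $\rho_\Phi$, with $\int\rho_\Phi=n$.

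\begin{lem}\label{l:crude}
Let $0<g\le1$, $n\ge1$ and $gn\le3$.

(a) For every $\rho\ge0$ with $\sqrt\rho\in H^1$, pointwise on $\R^{3n}$,
\[
gW\ge\sum_{j=1}^n(v*\rho)(x_j)-\frac{\|\rho\|_D^2}{2g}-C\sqrt n\,\big(1+\|\nabla\sqrt\rho\|^2\big).
\]

(b) If $\la\Phi,H_n\Phi\ra\le E(n)+1$, then
\[
\cH(g\rho_\Phi)\le e(gn)+Cg^{1/2},\qquad\|g\rho_\Phi-\rho_{gn}\|_D\le Cg^{1/4}.
\]

(c) $E(n+1)-E(n)\le e'(gn)+Cg^{1/4}$.
\end{lem}

\begin{proof}
(a) This is Onsager's argument. Put $v_\ell(x)=(1-e^{-|x|/\ell})/|x|$ with $\ell=n^{-1/2}$. Then $\hat v_\ell\ge0$, $v_\ell(0)=1/\ell$ and $0\le v-v_\ell\le\ell v^2$. The $v_\ell$-energy of the measure $g\sum_j\delta_{x_j}-\rho$ is nonnegative. Expand it and use \eqref{e:hardy}.

(b) Product states give $gE(n)\le e(gn)\le0$. From $-\frac12\Delta-v\ge-\frac12$ we get $g\|\nabla\Phi\|^2\le C$. Also $\|\nabla\sqrt{\rho_\Phi}\|\le\|\nabla\Phi\|$, by the Hoffmann-Ostenhof inequality \cite{LS}. Part (a) with $\rho=g\rho_\Phi$ now yields $g\la\Phi,H_n\Phi\ra\ge\cH(g\rho_\Phi)-Cg^{1/2}$. This proves the first bound, and the second follows from \eqref{e:id}.

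(c) The trial state $\Phi\otimes u_{gn}$ has energy
\[
\la\Phi,H_n\Phi\ra+e'(gn)+D(g\rho_\Phi-\rho_{gn},u_{gn}^2).
\]
Let $\Phi$ run through a minimizing sequence and apply (b).
\end{proof}

Fix $t_1\in(1,t_c)$ and put $\delta=(t_1-1)/4$.

\begin{lem}\label{l:screen}
There are $\eta>0$ and $r_0\ge1$, with $(1+2\delta)/r_0\le|e'(t_1)|/2\le1$, such that the following hold.

(a) If $\int\rho\le3$ and $\cH(\rho)\le e(t_1)+\eta$, then $(v*\rho)(x)\ge(1+2\delta)/|x|$ for $|x|\ge r_0$.

(b) Let $\sigma$ be a probability density such that $\delta\int F^2v\sigma\le\int|\nabla F|^2\sigma$ for all bounded Lipschitz $F$ vanishing on $B_{r_0}$. Then $\int_{|x|>r}\sigma\le Ce^{-c\sqrt r}$ for all $r>0$.
\end{lem}

\begin{proof}
(a) Take a smooth quadratic partition of unity on the scale $r$, whose inner member $\zeta$ equals one on $B_r$ and vanishes outside $B_{2r}$. The IMS formula gives
\[
\cH(\rho)\ge\cH(\zeta^2\rho)-C/r\ge e\Big(\int\zeta^2\rho\Big)-C/r .
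\]
Let $2\eta=e(1+3\delta)-e(t_1)>0$, and fix $r$ with $C/r<\eta$. Then $\int_{B_{2r}}\rho>1+3\delta$. Hence $(v*\rho)(x)\ge(1+3\delta)/(|x|+2r)$, and it suffices to take $r_0$ large.

(b) Use the Agmon weight $F=\min\{1,(|x|-r_0)_+\}\exp\sqrt{\delta\min\{|x|,L\}}$. For $|x|>r_0+1$ it satisfies $|\nabla F|^2\le\frac\delta4vF^2$. Letting $L\to\infty$ gives $\int_{|x|>r_0+1}e^{2\sqrt{\delta|x|}}v\sigma\le C$.
\end{proof}

\begin{prp}\label{p:decay}
There is a $g_0>0$ such that, if $N\ge2$, $0<g\le g_0$ and $H_N$ has a ground state $\Psi$, then
\[
\int_{|x|>r}\rho_\Psi\le CNe^{-c\sqrt r}\quad(r>0),\qquad t\le t_c+g^{1/5}.
\]
\end{prp}

Since $t<2$, the condition $g\le g_0$ is automatic for large $N$.

\begin{proof}
We claim that, for $|x|\ge r_0$,
\begin{equation}\label{e:barrier}
H_{N-1}+g\sum_{j<N}v(x-x_j)\ge E(N)+\frac{1+\delta}{|x|}.
\end{equation}
If $t\le t_1$, Lemma \ref{l:crude}(c) gives $E(N-1)-E(N)\ge|e'(t_1)|/2$, which suffices. Let $t>t_1$, and test \eqref{e:barrier} with a normalized $\Phi$. If $\la\Phi,H_{N-1}\Phi\ra>E(N-1)+1$, the inequality is clear. Otherwise Lemma \ref{l:crude}(b) shows that Lemma \ref{l:screen}(a) applies to $g\rho_\Phi$, and we use $E(N-1)\ge E(N)$. This proves the claim.

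Put $\sigma=\rho_\Psi/N$. For $F$ as in Lemma \ref{l:screen}(b), we apply \eqref{e:barrier} with $x=x_N$ and obtain
\[
\int|\nabla F|^2\sigma=\big\la F(x_N)\Psi,(H_N-E(N))F(x_N)\Psi\big\ra\ge\delta\int F^2v\sigma .
\]
The decay follows. Now test $g\rho_\Psi-\rho_{gN}$ against a cutoff on the scale $r$. By \eqref{e:hardy} and Lemma \ref{l:crude}(b),
\[
gN\le t_c+Cr^{1/2}g^{1/4}+Ce^{-c\sqrt r}.
\]
The choice $r=|\log g|^3$ gives the second assertion.
\end{proof}

\subsubsection{Hartree theory in a ball}

From now on $R\ge R_0$, with $R_0$ large. A superscript $R$ refers to Dirichlet conditions on $B_R$, and functions are extended by zero. For $t\ge0$ let
\[
\veps_0^R(t)=\min\big\{\la u,(-\Delta-v)u\ra+\tfrac t2\|u^2\|_D^2:\ u\in H^1_0(B_R),\ \|u\|=1\big\}.
\]
By compactness and convexity in $u^2$, there is a unique positive minimizer $u=u_t^R$, continuous in $t$. Its $H^1$ norm is bounded uniformly for $t\le3$. It satisfies
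\[
hu=0,\qquad h:=-\Delta+U\ge0,\qquad U=-v+t\,v*u^2-\mu .
\]
Here $\mu=\mu^R(t)$ is the derivative of the convex function $e^R=t\veps_0^R$. As $R\to\infty$ we have $e^R\downarrow e$, and hence $\mu^R\to e'$ pointwise. Put $P=|u\ra\la u|$ and $Q=1-P$.

Let $I_R=[0,t_c+R^{-2}]$. A family of functions on the intervals $I_R$, with values in normed spaces, is called \emph{tame} if the functions are $C^\infty$ and each derivative, including the zeroth, is bounded by some fixed power of $R$. A dot denotes $\partial_t$.

\begin{prp}\label{p:hartree}
For $t\in I_R$ we have
\[
h+P\ge\frac cR(1-\Delta),\qquad \dot\mu\ge c_0>0,
\]
with $c_0$ independent of $R$. The families $u\in H_0^1(B_R)$, $\mu$ and $\veps_0^R$ are tame.
\end{prp}

\begin{proof}
\emph{Step 1: the Coulomb barrier.} Since $e'(t_c)=0$, both parts of Lemma \ref{l:screen} apply to the critical minimizer. So $u_{t_c}^2$ has the decay stated there. Let $\zeta$ be a cutoff which equals one on $B_{R/2}$ and is supported in $B_R$. Insert into \eqref{e:id} the multiple of $\zeta^2\rho_{t_c}$ with mass $t_c+2R^{-2}$. This gives
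\[
e^R(t_c+2R^{-2})\le e(t_c)+CR^{-4}.
\]
As $e^R\ge e(t_c)$, convexity implies $\mu\le CR^{-2}$ on $I_R$. It also implies $e^R\le e(t_1)+\eta$ on $[t_1,t_c+R^{-2}]$, so Lemma \ref{l:screen}(a) applies there. For $t\le t_1$ we have $\mu\le\mu^R(t_1)\le e'(t_1)/2$. In both cases
\begin{equation}\label{e:U}
U(x)\ge\delta/|x|\qquad(r_0\le|x|\le R).
\end{equation}
In particular, $u^2$ has the decay of Lemma \ref{l:screen}(b), uniformly in $R$ and $t$.

\emph{Step 2: a weighted gap.} We show that for every $f\in H_0^1(B_R)$ there is a number $\alpha$ with
\begin{equation}\label{e:wgap}
\int\frac{|f-\alpha u|^2}{1+|x|}\le C\la f,hf\ra .
\end{equation}
The potential $U$ is bounded in $L^2(B_{2r_0})$. Harnack's inequality \cite{AS} therefore gives $\sup_{B_{r_0}}u\le C\inf_{B_{r_0}}u$. Let $\alpha$ be the mean of $f/u$ over $B_{r_0}$, and put $\varphi=f-\alpha u$. By the ground state representation and Poincar\'e's inequality,
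\[
\la f,hf\ra\ge\int_{B_{r_0}}u^2|\nabla(f/u)|^2\ge c\int_{B_{r_0}}|\varphi|^2 .
\]
On the other hand, by \eqref{e:U} and the form bound on $v$ in $H^1(B_{r_0})$,
\[
\la f,hf\ra=\la\varphi,h\varphi\ra\ge\delta\int_{|x|>r_0}v|\varphi|^2-C\int_{B_{r_0}}|\varphi|^2 .
\]
Together these prove \eqref{e:wgap}. Since $\|Qf\|\le\|\varphi\|$, we get $h+P\ge c/R$. Combining this with $h\ge\frac12(1-\Delta)-C$ gives the first assertion.

\emph{Step 3: tameness.} The equations $hu=0$ and $\|u\|^2=1$ are the zeros of a polynomial map $\R\times H_0^1\times\R\to H^{-1}\times\R$ in $(t,u,\mu)$. By \eqref{e:hardy} its coefficients are bounded uniformly in $R$. Its derivative in $(u,\mu)$ is
\[
(\varphi,y)\mapsto\big(h\varphi+2t\,u\,v*(u\varphi)-yu,\ 2\la u,\varphi\ra\big).
\]
Since $D$ is positive, Step 2 shows that this map has an inverse of norm at most $CR$. The implicit function theorem and repeated differentiation give tameness.

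\emph{Step 4: strict convexity.} Put $f=u+2t\dot u$, so that $\partial_t(tu^2)=uf$ and $\la u,f\ra=1$. Differentiate $hu=0$ and pair with $f$. This gives
\[
\dot\mu=2t\la\dot u,h\dot u\ra+\|uf\|_D^2 .
\]
Thus $\la f,hf\ra\le2t\dot\mu$ and $\|uf\|_D^2\le\dot\mu$. Write $f=\alpha u+\varphi$ as in \eqref{e:wgap}. Since $\int(1+|x|)u^2\le C$, we get $\int u|\varphi|\le C\sqrt{\dot\mu}$. Choose a fixed cutoff $0\le\zeta\le1$ with $\int\zeta u^2\ge\frac12$. By \eqref{e:hardy}, $|\int\zeta uf|\le C\sqrt{\dot\mu}$, and hence $|\alpha|\le C\sqrt{\dot\mu}$. Therefore $1=\alpha+\la u,\varphi\ra\le C\sqrt{\dot\mu}$.
\end{proof}

Letting $R\to\infty$, we see that $e(t)-c_0t^2/2$ is convex on $[0,t_c]$. In particular, $e'(t)\le-c_0(t_c-t)$ there. By Lemma \ref{l:crude}(c), for $g\le1$,
\begin{equation}\label{e:exist}
E(N)<E(N-1)\qquad\text{if }t\le t_c-Cg^{1/4}.
\end{equation}

\subsubsection{The $N$-body problem in a ball}

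Let $H_N^R$ be the Dirichlet Hamiltonian with $g=t/(N-1)$. Denote its lowest eigenvalue by $E^R$, its positive ground state by $\Psi^R$, and the reduced density matrices of $\Psi^R$ by $\gamma_k^R$.

\begin{prp}\label{p:ball}
There are tame families $\veps_j^R$ and $\gamma_{k,j}^R$, the latter in trace norm, with $\veps_0^R$ as above, $\gamma^R_{k,0}=P^{\otimes k}$ and $\veps_j^R(0)=0$ for $j\ge1$, such that the following holds. For all $m,k$ there is an $A$ such that, for $N\ge R^A$ and $t\in I_R$, the operator $H_N^R$ has a spectral gap of at least $c/R$ above $E^R$, and
\[
\Big|\frac{E^R}N-\sum_{j=0}^m\frac{\veps_j^R(t)}{N^{j}}\Big|+\Big\|\gamma_k^R-\sum_{j=0}^m\frac{\gamma_{k,j}^R(t)}{N^{j}}\Big\|_{\rm tr}\le\frac{R^A}{N^{m+1}} .
\]
\end{prp}

The proof occupies the rest of this subsection. Let $\cF$ be the bosonic Fock space over $L^2(B_R)$, with number operator $\cN$. Let $\cF_\perp\subset\cF$ be the Fock space over $QL^2(B_R)$. With $\bT=\dG(1-\Delta)\ge\cN$, define
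\[
\|\chi\|_k=\|(\cN+1)^k\chi\|,\qquad\|\chi\|_{k,+}=\|(\cN+1)^k(\bT+1)^{1/2}\chi\| .
\]
Split the annihilation field as $a_x=u(x)a_0+b_x$, where $a_0=a(u)$. Put
\[
\tilde v(x,y)=v(x-y)-(v*u^2)(x)-(v*u^2)(y)+\|u^2\|_D^2 .
\]
Then $H_N^R=N\veps_0^R+\sum_jh_j+g\sum_{i<j}\tilde v(x_i,x_j)$, and $\int\tilde v(x,y)u(y)^2dy=0$. In second quantization this reads
\begin{equation}\label{e:2q}
H_N^R-N\veps_0^R=\dG(h)+g\big[a_0^*a_0\bK+(\bA^*a_0^2+\bB^*a_0+{\rm h.c.})+\bV\big].
\end{equation}
Here $\bK=\dG(K)$, where $K=QK_0Q\ge0$ and $K_0$ has the kernel $u(x)v(x-y)u(y)$. The other operators are
\begin{gather*}
\bA=\tfrac12\iint K(x,y)\,b_xb_y,\qquad \bB=\iint\tilde v(x,y)u(y)\,b_x^*b_yb_x,\\
\bV=\tfrac12\iint\tilde v(x,y)\,b_x^*b_y^*b_yb_x .
\end{gather*}
By Hardy's inequality, $\sup_x\|\tilde v(x,\cdot)u\|\le C$, the Hilbert--Schmidt norm of $K$ is at most $C$, and $\tilde v^2\le C(1-\Delta_x)$. Also $\tilde v\ge-C$. Working in each particle number sector, we obtain
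\begin{equation}\label{e:bounds}
\begin{gathered}
\|\bK\chi\|_k+\|\bA^\#\chi\|_k\le C\|\chi\|_{k+1},\qquad\|\bB^\#\chi\|_k\le C\|\chi\|_{k+3/2},\\
\|\bV\chi\|_k\le C\|\chi\|_{k+3/2,+},\qquad\bV\ge-C\cN^2 .
\end{gathered}
\end{equation}
Here $\#$ stands for the operator or its adjoint. Since $u$ is tame, these operators are tame between the indicated norms.

The Bogoliubov Hamiltonian on $\cF$ is
\[
\bH_0=\dG(h+P)+t(\bK+\bA+\bA^*).
\]
The term $\dG(P)$ vanishes on $\cF_\perp$. It allows us to work in a space that does not depend on $t$.

\begin{lem}\label{l:bog}
(a) We have $\bH_0\ge(c/R)\bT-CR$. The lowest eigenvalue $\beta_0\le0$ of $\bH_0$ is simple, with a gap of at least $c/R$ above it. It has a real normalized eigenvector $\chi_0\in\cF_\perp$.

(b) The eigenvalue $\beta_0$ is tame, and $\chi_0$ is tame in all norms $\|\cdot\|_{k,+}$. If $f\perp\chi_0$ is tame in all norms $\|\cdot\|_k$, then the solution $\chi\perp\chi_0$ of $(\bH_0-\beta_0)\chi=f$ is tame in all norms $\|\cdot\|_{k,+}$.
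\end{lem}

\begin{proof}
(a) For a single mode, $\lambda\ge0$ and $\theta>0$, we have
\[
(\lambda+\theta)a^*a+\tfrac\lambda2(a^2+a^{*2})\ge-\lambda^2/(2\theta).
\]
Diagonalizing $K$ gives $t(\bK+\bA+\bA^*)\ge-\theta\cN-C/\theta$. Take $\theta$ to be a small multiple of $1/R$ and use Proposition \ref{p:hartree}. This proves the lower bound. Thus $\bH_0$ has the form domain of $\bT$ and compact resolvent. The vacuum shows that $\beta_0\le0$.

For the gap we argue as in \cite{GS}. Compress $\bH_0$ to the Fock space over the first $n$ real eigenfunctions of $h+P$. Let $\tilde h_n$ and $K_n$ be the compressions of $h+P$ and $K$. We obtain a harmonic oscillator whose squared frequencies are the eigenvalues of
\[
\tilde h_n^{1/2}(\tilde h_n+2tK_n)\tilde h_n^{1/2}\ge\tilde h_n^2\ge(c/R)^2 .
\]
Its gap is therefore at least $c/R$. These Fock spaces exhaust a form core, so the two lowest eigenvalues converge as $n\to\infty$. Finally $\chi_0\in\cF_\perp$, because the mode $u$ enters $\bH_0$ only through $a_0^*a_0$.

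(b) Suppose that $(\bH_0-\beta_0)\chi=f$, and let $G=\min\{\cN+1,L\}^k$. Only $\bA$ and $\bA^*$ fail to commute with $G$. By \eqref{e:bounds},
\[
|\la\chi,[G,[G,\bH_0]]\chi\ra|\le C\|G\chi\|^2,
\]
uniformly in $L$. The IMS formula and part (a) give
\[
\|\bT^{1/2}G\chi\|^2\le C_1R^2\big(\|G\chi\|^2+\|Gf\|^2\big).
\]
The part of $C_1R^2\|G\chi\|^2$ with $\cN\ge2C_1R^2$ is absorbed by the left side. On the remaining part, $G\le R^C$. Letting $L\to\infty$, we find
\begin{equation}\label{e:res}
\|\chi\|_{k,+}\le R^C\big(\|f\|_k+\|\chi\|\big).
\end{equation}
By the gap, also $\|\chi\|\le CR\|f\|+|\la\chi_0,\chi\ra|$.

The $t$-derivatives of $h+P$ of positive order are bounded operators. Hence $\dot\bH_0$ is tame from $\|\cdot\|_{k+1}$ to $\|\cdot\|_k$, and $\bH_0$ is a smooth family of forms on a fixed domain. So $\beta_0$ is smooth, and $\chi_0$ and the solution $\chi$ are smooth in the form norm.

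Now differentiate the equations for $\chi_0$ and $\chi$, together with
\[
\dot\beta_0=\la\chi_0,\dot\bH_0\chi_0\ra,\qquad\|\chi_0\|=1,\qquad\la\chi_0,\chi\ra=0 .
\]
Each derivative of $\chi_0$ or $\chi$ solves an equation of the same type. Its right side and its component along $\chi_0$ are determined by $f$ and by derivatives already estimated. Induction with \eqref{e:res} bounds all derivatives in all norms by powers of $R$. These bounds also give smoothness in those norms.
\end{proof}

\begin{lem}\label{l:gap}
If $N\ge R^{25}$ and $t\in I_R$, the second eigenvalue of $H_N^R$ is at least $N\veps_0^R+\beta_0+c/R$.
\end{lem}

\begin{proof}
Following \cite{LNSS}, identify the $N$-particle space with the subspace $\{\cN\le N\}$ of $\cF_\perp$ through the unitary map
\[
(\chi^{(n)})_{n\le N}\mapsto\sum_{n\le N}\frac{(a_0^*)^{N-n}}{\sqrt{(N-n)!}}\,\chi^{(n)} .
\]
Let $\bG$ be the image of \eqref{e:2q}. It is obtained by replacing $a_0^*a_0$, $a_0^2$ and $a_0$ with $N-\cN$, $\sqrt{(N-\cN)(N-\cN-1)}$ and $\sqrt{N-\cN}$.

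Put $M=N^{3/4}$. On vectors with $\cN\le2M$, the bounds \eqref{e:bounds} give $\bG\ge\bH_0-CN^{-1/8}(\cN+1)$. By Lemma \ref{l:bog}(a), $\cN+1\le CR(\bH_0-\beta_0)+CR^2$. So on these vectors
\[
\bG-\beta_0\ge\tfrac12(\bH_0-\beta_0)-CR^2N^{-1/8}.
\]
Lemma \ref{l:crude}(a) with $\rho=tu^2$ gives $\bG\ge\dG(h)-C\sqrt N$. (For $t=0$ this is trivial.) On vectors with $\cN\ge M$, therefore,
\[
\bG-\beta_0\ge cM/R-C\sqrt N\ge1 .
\]

Choose functions $G_1,G_2$ of $\cN$ with $G_1^2+G_2^2=1$ and Lipschitz constant $C/M$, supported in $\{\cN\le2M\}$ and $\{\cN\ge M\}$ respectively. The IMS error involves only the $\bA$ and $\bB$ terms on $\{\cN\le2M+2\}$, where they have norm at most $CM$. So this error is at most $C/M$. If $G_1\chi\perp\chi_0$, we conclude that
\[
\la\chi,(\bG-\beta_0)\chi\ra\ge\big(c/R-CR^2N^{-1/8}-C/M\big)\|\chi\|^2 .
\]
Since $R^2N^{-1/8}\le R^{-9/8}$, the min-max principle finishes the proof.
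\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ball}]
Put $s=N^{-1/2}$. Define a contraction $J$ from $\cF_\perp$ to the $N$-particle space by
\[
J\chi=\sum_{n\le N}w_n\frac{(a_0^*)^{N-n}}{\sqrt{(N-n)!}}\,\chi^{(n)},\qquad w_n^2=\prod_{l=0}^{n-1}(1-ls^2).
\]
Note that $w_n=0$ for $n>N$, so that $J^*J=w_\cN^2$. Let $B$ be a monomial in $b$ and $b^*$ that changes $\cN$ by $q-p$. A direct computation in each sector gives
\begin{equation}\label{e:J}
(a_0^*)^pa_0^qB\,J=N^{(p+q)/2}J\,\Pi_pB,\qquad\Pi_p=\prod_{l=0}^{p-1}\big(1-s^2(\cN+l)\big).
\end{equation}
By \eqref{e:2q}, it follows that $(H_N^R-N\veps_0^R)J=J\bH(s)$ on $\cF_\perp$, where
\[
\bH(s)=\dG(h+P)+\frac t{1-s^2}\big[\Pi_1\bK+\bA^*+\Pi_2\bA+s(\bB^*+\Pi_1\bB)+s^2\bV\big].
\]
We have $\bH(0)=\bH_0$. Let $\bH_j$ be the Taylor coefficients of $\bH(s)$. For $j\ge1$ they are tame from $\|\cdot\|_{k+3,+}$ to $\|\cdot\|_k$. Between these norms, the Taylor remainder after order $m$ is $O(s^{m+1})$.

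For $l\ge1$, define real numbers $\beta_l$ and real vectors $\chi_l\in\cF_\perp$, orthogonal to $\chi_0$, by
\[
\beta_l=\sum_{j=1}^l\la\chi_0,\bH_j\chi_{l-j}\ra,\qquad(\bH_0-\beta_0)\chi_l=\sum_{j=1}^l(\beta_j-\bH_j)\chi_{l-j}.
\]
They are tame by Lemma \ref{l:bog}(b). The equations and \eqref{e:bounds} show that $\chi_l$ lies in the domain of $\dG(h)$. Conjugation with $(-1)^\cN$ maps $\bH(s)$ to $\bH(-s)$. Hence $\chi_0$ has a definite parity, $\chi_l$ has $(-1)^l$ times that parity, and $\beta_l=0$ for odd $l$.

Put $\chi=\sum_{l\le m}s^l\chi_l$ and $\beta=\sum_{l\le m}s^l\beta_l$. Using $0\le1-w_n^2\le n^2s^2$, we find
\[
\|(H_N^R-N\veps_0^R-\beta)J\chi\|\le R^Cs^{m+1},\qquad\big|\,\|J\chi\|-1\big|+|\beta-\beta_0|\le R^Cs .
\]
Let $N\ge R^A$ with $A$ large. Then $H_N^R$ has an eigenvalue within $R^Cs^{m+1}$ of $N\veps_0^R+\beta$. By Lemma \ref{l:gap} it is the lowest one, and the gap above it is at least $c/R$. Moreover $J\chi/\|J\chi\|$ is within $R^Cs^{m+1}$ of $\pm\Psi^R$. As $m$ is arbitrary, this proves the expansion of $E^R$, with $\veps_j^R=\beta_{2j-2}$ for $j\ge1$. These coefficients vanish at $t=0$, where $\bH(s)=\dG(h+P)$.

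Now let $O$ be a $k$-particle operator with $\|O\|\le1$. Its normal-ordered second quantization is a finite sum of terms $(a_0^*)^pa_0^qB$. Here $B$ contains $r=2k-p-q$ factors $b$ or $b^*$. It is tame from $\|\cdot\|_{l+k}$ to $\|\cdot\|_l$, uniformly in $O$. By \eqref{e:J}, such a term contributes
\[
\frac{N^k(N-k)!}{N!}\;s^r\;\frac{\la\chi,w_\cN^2\Pi_pB\chi\ra}{\la\chi,w_\cN^2\chi\ra}
\]
to the expectation of $O\otimes1$ in the state $J\chi/\|J\chi\|$.

The coefficient of $s^{2j}$ in $w_n^2$ is at most $n^{2j}/j!$ in absolute value, and $0\le w_n^2\le1$. Distinguishing $ns\le1$ from $ns>1$, we see that the remainder after order $s^{2j}$ is at most $C(ns)^{2j+2}$. So each contribution has an expansion in $s$ with tame coefficients and a remainder bounded by $R^Cs^{m+1}$. Odd powers vanish by parity, since $q-p\equiv r \pmod 2$. The total coefficient of $s^0$ is $\la u^{\otimes k},Ou^{\otimes k}\ra$. All bounds are uniform in $O$, and the trace class is the dual of the compact operators. This proves the expansion of $\gamma_k^R$.
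\end{proof}

\subsubsection{Removing the ball}

We write $O(R^{-\infty})$ for a quantity that decays faster than every power of $R$. Fix $L$, and let $R^A\le N\le R^L$ and $t\in I_R$. Suppose that $H_N$ has a ground state $\Psi$. Put $\Theta=\prod_j\zeta(x_j)$, with the cutoff $\zeta$ from Step 1 of the proof of Proposition \ref{p:hartree}. By Proposition \ref{p:decay},
\[
\|(1-\Theta)\Psi\|^2+\la\Theta\Psi,(H_N-E(N))\Theta\Psi\ra=\|(1-\Theta)\Psi\|^2+\|\Psi\nabla\Theta\|^2\le CNe^{-c\sqrt R}.
\]
Since $E(N)\le E^R$, the gap in Proposition \ref{p:ball} gives
\begin{equation}\label{e:cut}
|E^R-E(N)|+\|\Psi^R-\Psi\|=O(R^{-\infty}).
\end{equation}

Let $Y^R(N,t)$ stand for either $E^R/N$ or $\gamma_k^R$. Let $y_j^R(t)$ be its coefficients in Proposition \ref{p:ball}.

\begin{lem}\label{l:limit}
There are $C^\infty$ functions $y_j$ on $[0,t_c]$ such that $y_j^R-y_j$ and each of its derivatives are $O(R^{-\infty})$, uniformly on $[0,t_c]$.
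\end{lem}

\begin{proof}
Let $R\le R'\le2R$ and $d_j=y_j^R-y_j^{R'}$. Fix $m$ and a large $L$, and put $M=\lceil R^L\rceil$. Let $0<t\le t_c-M^{-1/5}$ and $N=lM$, with $l=1,\dots,m+1$. For large $R$, a ground state exists by \eqref{e:exist}. So \eqref{e:cut} gives $Y^R-Y^{R'}=O(R^{-\infty})$, and Proposition \ref{p:ball} yields
\[
\sum_{j=0}^m d_j(t)M^{-j}\,l^{-j}=O(R^AM^{-m-1}),\qquad l=1,\dots,m+1 .
\]
Inverting this Vandermonde system, we get $d_m(t)=O(R^{A-L})$. Tameness extends the bound to all of $[0,t_c]$, with an additional error $O(R^{C-L/5})$. The exponents $A$ and $C$ do not depend on $L$. Hence $\|d_m\|_\infty=O(R^{-\infty})$.

The interpolation inequality
\[
\|d^{(i)}\|_\infty\le C\big(\|d\|_\infty+\|d\|_\infty^{1/2}\|d^{(2i)}\|_\infty^{1/2}\big)
\]
and tameness give the same bound for all derivatives. Summation over dyadic radii completes the proof.
\end{proof}

This defines $\veps_j$ and $\gamma_{k,j}$. Clearly $t\veps_0=e$, and $\veps_j(0)=0$ for $j\ge1$. Proposition \ref{p:hartree} gives $\kappa\ge c_0$ on $[0,t_c]$. For $0<t\le t_c$, identity \eqref{e:id} shows that $t(u_t^R)^2\to\rho_t$ in the norm $\|\cdot\|_D$. Since the $u_t^R$ are normalized and bounded in $H^1$, they converge to $u_t$ in $L^2$. This identifies $\gamma_{k,0}$. We extend all $y_j$ smoothly past $t_c$, which is possible by Borel's lemma.

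Given $m$ and $k$, take $R=N^\alpha$ with $\alpha>0$ small. We claim that
\begin{equation}\label{e:Y}
Y^R(N,t)=\sum_{j=0}^my_j(t)N^{-j}+O(N^{-m-1})\qquad(0\le t\le t_c+N^{-1/6}).
\end{equation}
For $\alpha\le1/12$ these $t$ lie in $I_R$. Apply Proposition \ref{p:ball} to order $m+1$. Its error is at most $N^{-m-1}$ if $\alpha A\le1$. It remains to replace $y_j^R$ by $y_j$ for $j\le m+1$. For $t\le t_c$, Lemma \ref{l:limit} allows this. For $t>t_c$, expand $y_j^R-y_j$ at $t_c$ to order $6(m+2)$. The Taylor coefficients are $O(R^{-\infty})$. The remainder is $O(R^CN^{-m-2})$, which suffices if $\alpha C\le1$. This proves \eqref{e:Y}.

If a ground state exists and $N$ is large, Proposition \ref{p:decay} gives
\begin{equation}\label{e:range}
t\le t_c+CN^{-1/5}.
\end{equation}
So \eqref{e:cut} and \eqref{e:Y} imply \eqref{e:E} and \eqref{e:gamma}. Theorem \ref{t:exp} is proved. \qed

\medskip
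We record two further consequences. Put
\[
\Sigma_m(N,g)=\sum_{j=0}^m\veps_j\big(g(N-1)\big)N^{1-j}.
\]
Since $E(N)\le E^R$, we have for large $N$, whether or not a ground state exists,
\begin{equation}\label{e:upper}
E(N,g)\le\Sigma_m(N,g)+CN^{-m}\qquad(t\le t_c+N^{-1/6}).
\end{equation}
Next, if a ground state exists, $t\ge1/4$ and $N$ is large, then
\begin{equation}\label{e:W}
\la\Psi,W\Psi\ra=N(N-1)\veps_0'(t)+(N-1)\veps_1'(t)+O(1).
\end{equation}
Indeed, $E^R$ is concave in $t$, with derivative $\la\Psi^R,W\Psi^R\ra/(N-1)$. This derivative lies between the two one-sided difference quotients with step $N^{-2}$. By \eqref{e:Y} with $m=3$, both equal $N\veps_0'+\veps_1'+O(1/N)$. Hardy's inequality gives $\|W\Psi\|+\|W\Psi^R\|\le CN^2$. So \eqref{e:cut} allows us to replace $\Psi^R$ by $\Psi$.

\subsection{Proof of Theorem \ref{t:convex}}

Let $Z$ be large, and write $t_n=g(n-1)$. Let $N_1$ be the largest particle number for which a ground state exists. Then $Z\le N_1<2Z+1$. By \eqref{e:range}, the condition in \eqref{e:upper} holds for all large $n\le N_1$.

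Put $\Sigma(n)=\Sigma_{10}(n,g)$, for real $n$. For $j\ge2$ we have $|\veps_j(t_n)|\le Cgn$, because $\veps_j(0)=0$. Differentiating twice in $n$ gives
\begin{equation}\label{e:second}
\Sigma''(n)=g\kappa(t_n)+O(g^2+gn^{-2})\ge c_0g/2\qquad(Z^{1/5}-1\le n\le N_1).
\end{equation}
In this range the errors in \eqref{e:E} and \eqref{e:upper} are $O(n^{-10})=O(g^2)$.

We first show that every $n<N_1$ has a proper ground state. For $n<Z+1$ this is Zhislin's theorem. Let $Z+1\le n<N_1$, and assume inductively that $n-1$ has a ground state. Applying \eqref{e:E} to $N_1$ and \eqref{e:upper} to $N_1-1$, we get
\[
\Sigma(N_1)-\Sigma(N_1-1)\le E(N_1)-E(N_1-1)+Cg^2\le Cg^2 .
\]
Now apply \eqref{e:upper} to $n$ and \eqref{e:E} to $n-1$, and use \eqref{e:second}. This gives
\[
E(n)-E(n-1)\le\Sigma(n)-\Sigma(n-1)+Cg^2\le-c_0g/2+Cg^2<0,
\]
which completes the induction.

Thus \eqref{e:E} applies to all large $n\le N_1$. For $Z^{1/5}\le n<N_1$, \eqref{e:second} yields
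\begin{equation}\label{e:diff}
E(n+1)-2E(n)+E(n-1)=g\kappa(t_n)+O(g^{6/5})>0 .
\end{equation}

For $n\le Z^{1/5}+1$ we perturb around $g=0$. Since $W\ge0$, the second min-max value of $H_n$ is at least $-n/4+3/16$. Also $\|Wu_0^{\otimes n}\|\le Cn^2$. Temple's inequality gives
\[
E(n)=-\frac n4+g\binom n2\|u_0^2\|_D^2+O(g^2n^4).
\]
As $\kappa(0)=2\veps_0'(0)=\|u_0^2\|_D^2$, this proves \eqref{e:diff} for $1\le n\le Z^{1/5}$ as well.

Finally, for $n\ge N_1$ the HVZ theorem gives $E(n+1)=E(n)\le E(n-1)$. The second difference is therefore nonnegative there too. Since $\Nmax\in\{N_1-1,N_1\}$, all assertions follow. \qed

\subsection{Proof of Theorem \ref{t:thr}}

Fix a large $N$, and let $\mathcal G$ be the set of $g>0$ for which a ground state exists. It contains $(0,1/(N-1))$ and lies in $(0,2/(N-1))$. By Proposition \ref{p:decay}, the ground states are tight. They are also bounded in $H^1$. Hence they are precompact in $L^2$, and $\mathcal G$ is closed in $(0,\infty)$ by lower semicontinuity. Let $g_*=\max\mathcal G$.

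The binding energy $I(g)=E(N-1,g)-E(N,g)\ge0$ is continuous. The set $\{I>0\}$ is open and contained in $\mathcal G$. So $I=0$ on $[g_*,\infty)$.

Let $g\in\mathcal G$ with $t\ge1/2$, and let $\Psi_N$ be the ground state. By the proof of Theorem \ref{t:convex}, $N-1$ particles have a proper ground state $\Psi_{N-1}$. In particular, $E(N-1,\cdot)$ is differentiable at $g$. We use the Feynman--Hellmann formula for $N-1$ particles, and $\Psi_N$ as a trial state for $N$ particles. As $\theta\downarrow0$, this gives
\begin{align*}
I(g-\theta)-I(g)&\ge\theta\big(\la\Psi_N,W\Psi_N\ra-\la\Psi_{N-1},W\Psi_{N-1}\ra\big)+o(\theta)\\
&=\theta\big(N\kappa(t)+O(1)\big)+o(\theta).
\end{align*}
The last line follows from \eqref{e:W}, applied at $t$ and at $t-g$. Hence $I(g-\theta)>I(g)$ for small $\theta>0$.

Now let $1/(2(N-1))\le g_1<g_*$. By what we have just shown at $g_*$, the maximum of $I$ on $[g_1,g_*]$ is positive. So it is attained at a point of $\mathcal G$. That point must be $g_1$, since otherwise $I$ would be larger slightly to its left. Thus $I>0$ on $(0,g_*)$. This proves the first two assertions, with $Z_*(N)=1/g_*$.

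Put $t_*=g_*(N-1)$. By \eqref{e:exist} and \eqref{e:range}, $t_*\to t_c$ as $N\to\infty$. At $g_*$, both $N$ and $N-1$ particles have ground states, of equal energy. So \eqref{e:E} gives
\[
\Sigma_m(N,g_*)-\Sigma_m(N-1,g_*)=O(N^{-m}).
\]
Write $y=1/N$, so that $g=ty/(1-y)$. The terms with $j=0$ in $\Sigma_m(N,g)-\Sigma_m(N-1,g)$ combine to
\[
\veps_0(t)+t\int_0^1\veps_0'(t-\theta g)\,d\theta .
\]
The whole difference is therefore a smooth function $\Gamma_m(t,y)$ near $(t_c,0)$. For $m\ge2$,
\[
\Gamma_m(t,y)=(t\veps_0)'(t)+yt\big(\veps_0'(t)+\veps_1'(t)-\tfrac12\kappa(t)\big)+O(y^2).
\]
We have $\Gamma_m(t_c,0)=e'(t_c)=0$ and $\partial_t\Gamma_m(t_c,0)=\kappa(t_c)>0$. By the implicit function theorem, $t_*=\tau_m(1/N)+O(N^{-m})$, where $\tau_m$ is smooth and
\[
\tau_m(y)=t_c\big(1+(\nu-1)y\big)+O(y^2).
\]
Since $Z_*(N)=(N-1)/t_*$ and $m$ is arbitrary, \eqref{e:Z} follows. The formula for $\Nmax$ follows from $Z_*(\Nmax)<Z\le Z_*(\Nmax+1)$. \qed

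\subsection{Proofs of the Corollaries}

For Corollary \ref{c:all}, let $n=\min\{N,\Nmax(Z)\}$. Then $E(N)=E(n)$, and $n$ particles have a ground state. By \eqref{e:E},
\[
E(n)=Zt_n\veps_0(t_n)+\veps_0(t_n)+\veps_1(t_n)+O(1/n).
\]
If $t_n\neq\tau$, then by Theorem \ref{t:thr} both numbers are within $C/Z$ of $t_c$. Since $(t\veps_0)'(t_c)=0$, replacing $t_n$ by $\tau$ costs $O(1/Z)$. \qed

\smallskip
For Corollary \ref{c:born}, \eqref{e:gamma} and $t\le t_c+C/N$ show that the $k$-th and $2k$-th marginals of $\Psi^2$ are within $C/N$, in $L^1$, of the corresponding products of $u_t^2$. Expand the square, and note that only a fraction $O(1/N)$ of the pairs of index sets overlap. \qed

\section{Concluding remarks}

Theorem \ref{t:thr} reduces the large-$N$ case of the third conjecture of \cite{Kie}, that $Z_*(N)/N$ increases, to a question about the constant $\nu$. Indeed, by \eqref{e:Z},
\[
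\frac{Z_*(N+1)}{N+1}-\frac{Z_*(N)}N=\frac{\nu}{t_cN^2}+O(N^{-3}).
\]
So the conjecture holds for large $N$ if $\nu>0$, and it fails if $\nu<0$. The same sign decides whether a ground state exists for large $N$ at exactly $Z=N/t_c$. Such existence is asserted in \cite[Corollary 1]{Kie} on the basis of \cite{BL}. We can derive it from \cite{BL} only for $Z=\lambda N$ with $\lambda>1/t_c$, and we have not used it. We expect that $\nu>0$, but we have not proved this. It seems to require quantitative information on the critical Hartree minimizer.

We have not estimated $Z_0$ and $N_0$. Convexity and the uniqueness of the binding threshold thus remain open for a bounded range of $Z$ and $N$. Our argument depends on condensation and says nothing about fermions.

\end{document}
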